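# Sumsets expand optimally under multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $|Z(A+B)|\ge N^{2-o(1)}$ for all $N$-element sets $A,B,Z\subset\mathbb C$. In particular $|A(A+A)|\ge |A|^{2-o(1)}$, as conjectured by Balog, and $|AA+AA|\ge|A|^{2-o(1)}$. The $n$-fold product set of $A\pm A$ has at least $|A|^{n-o(1)}$ elements. All these exponents are sharp. The $n$-fold product set of a Hilbert cube $Q$ has at least $|Q|^{(n+1)/2-o(1)}$ elements, which proves a conjecture of Shkredov in a strong form. We also show that $n$ points in the plane determine at least $n^{3/4-o(1)}$ dot products. The main step is that $A+B$ meets at least $N/r^{O(1)}$ cosets of any multiplicative group of rank $r\ge2$.

## 1. Introduction

Write $U^{(n)}$ for the $n$-fold product set of $U$. Shkredov [19] studied products of Hilbert cubes $Q=a_0+\{0,a_1\}+\dots+\{0,a_d\}\subset\mathbb R$. He proved $|QQ|\ge|Q|^{100/79-o(1)}$ and remarked that the exponent can be raised to $52/41$. He conjectured that for every $m$ there is an $n$ with $|Q^{(n)}|\gg|Q|^m$, and asked whether the growth is polynomial.

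A cube is a sum of two sets of size at least about $|Q|^{1/2}$. So this is a case of a basic sum-product question: by how much does multiplication by a sumset expand a set? We answer it up to a subpolynomial factor.

**Theorem 1.** There is an absolute constant $C$ with the following property. Let $A,B\subset\mathbb C$ have $|A|=|B|=N\ge2$, let $Z\subset\mathbb C^*$ be finite, and let $M\ge\max(N,|Z|,3)$. Then for some $a\in A$,
$$|Z(a+B)|\ \ge\ |Z|\,N\exp\big(-C(\log M)^{2/3}\big).$$

**Corollary 2.** Fix $n\ge1$. For finite $A\subset\mathbb C$ and Hilbert cubes $Q\subset\mathbb C$:

1. $|A(A\pm A)|\ge|A|^{2-o(1)}$ and $|AA\pm AA|\ge|A|^{2-o(1)}$.
2. $|(A\pm A)^{(n)}|\ge|A\pm A|\,|A|^{n-1-o(1)}$.
3. $|Q^{(n)}|\ge|Q|^{(n+1)/2-o(1)}$. In particular, Shkredov's conjecture holds with $n=2m$.

Part 1 is sharp for $A=\{1,\dots,N\}$. Part 2 is sharp both for that set and for $\{2,4,\dots,2^N\}$.

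Theorem 1 rests on the following arithmetic result. The rank of an abelian group $\Gamma$ is $\dim_{\mathbb Q}\Gamma\otimes\mathbb Q$.

**Theorem 3.** There is an absolute constant $c>0$ with the following property. Let $A,B\subset\mathbb C$ be disjoint sets of size $N$, let $w:B\to\mathbb C^*$ be any function, and let $\Gamma\le\mathbb C^*$ have rank at most $r$, where $r\ge1$. Then for some $a\in A$ the set $\{w(b)(a-b):b\in B\}$ meets at least $cN/r^{360}$ cosets of $\Gamma$.

**Corollary 4.** If $A,B$ are sets of $N$ positive integers, then $\prod_{a\in A,b\in B}(a+b)$ has $\gg N^{1/360}$ distinct prime factors. In a number field of degree $d$, a set whose nonzero differences are all units has $O(d^{360})$ elements.

**Theorem 5.** Every set $P$ of $n$ points in $\mathbb R^2$ satisfies $|\{p\cdot p':p,p'\in P\}|\ge n^{3/4-o(1)}$.

### Previous results

The best earlier bounds known to me are as follows.

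* **$A(A+A)$.** Balog conjectured the exponent $2$; see [14]. For real sets the Szemerédi–Trotter theorem gives $3/2$. Murphy, Roche-Newton and Shkredov [14] reached $3/2+5/242$; see Bloom [3] for later small refinements.
* **$AA+AA$.** Rudnev and Stevens [18] obtained $127/80$. A proof of the exponent $2$ was once claimed and then withdrawn; see [11].
* **$(A\pm A)^{(n)}$.** Roche-Newton and Rudnev [16] proved $|(A\pm A)^{(2)}|\gg|A|^2/\log|A|$ for real sets. Balog, Roche-Newton and Zhelezov [1] obtained the exponent $17/8$ for $(A-A)^{(3)}$ and conjectured that it tends to infinity with $n$. Theorems of Bourgain–Chang type [9, 10] give slowly growing exponents in problems of this kind. I know of no earlier exponent linear in $n$, for sumsets or for cubes.
* **Rank.** Unit-equation bounds [2] show that a group containing $A+B$ has rank $\gg\log N$. In Corollary 4 the classical bounds are $\gg\log N$, due to Győry, Stewart and Tijdeman [7], and $2^d$, due to Lenstra [12]. I recall a 2026 announcement of a bound of order $N^{1/2}$ when $A=B\subset\mathbb N$ (Erdős Problem 126), and claim no novelty for that case.
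* **Dot products.** Hanson, Roche-Newton and Senger [8] passed the exponent $2/3$. The record was $199/295=0.674\ldots$, due to Lu [13].

Several neighbouring statements are false over $\mathbb R$. The sum-product conjecture fails [4], and so does $|AA+A|\ge|A|^{2-o(1)}$ [17]. Theorem 1 itself fails if $A$ has only $N^\alpha$ elements with $\alpha<1$ [5]. We do not improve the exponent for $\max(|A+A|,|AA|)$, and we do not claim that the exponents for cubes or dot products are sharp.

### Method

The product formula assigns weights to subsets of $A\cup B$ so that the three ways of splitting any four points into two pairs have equal total weight. If Theorem 3 fails, we construct a random quadruple whose cross-ratio lies in $\Gamma$. Low rank makes the small subsets negligible, and a variance inequality shows that the large subsets see the quadruple as nearly independent. A second use of low rank then forces an impossible configuration of six complex numbers. Separately, an entropy argument converts a small product set into a small number of cosets.

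Turning the product formula into a variance inequality over nested partitions is an idea from OpenAI's proof of the weak pinned distance theorem [15]. Section 4 uses a submodularity inequality of the kind central to Gowers, Green, Manners and Tao [6]. Its conclusion is in the spirit of A. Cohen's work on sets of moderate doubling in $\mathbb F_2^n$. No theorem from these works is assumed.

Logarithms are natural. Constants in $O(\cdot)$ and $\ll$ are absolute in Sections 2–4.

## 2. Cross-ratios and cuts

Let $F$ be a number field and $X\subset F$ a set of $2N$ points. For a place $v$, let $|\cdot|_v$ extend the usual or $p$-adic absolute value of $\mathbb Q$, and put $d_v=[F_v:\mathbb Q_v]/[F:\mathbb Q]$. Fix a finite set $S$ of places, containing the infinite ones, outside which all nonzero differences from $X$ are units. Then
$$\sum_{v\in S}d_v\log|x-y|_v=0\quad(x\ne y\in X),\qquad \sum_{v\mid\infty}d_v=1.\tag{1}$$
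Give $\mathbb R^S$ the norm $\|u\|=\sum_v d_v|u_v|$.

A *site* is a pair $\omega=(v,\theta)\in S\times[0,1)$. Sites carry the measure $d\omega=d_v\,d\theta$. For finite $v$ put $|x|_\omega=|x|_v$. For infinite $v$, with embedding $\sigma_v:F\to\mathbb C$, put
$$|x|_\omega=2\,|\mathrm{Re}(e^{\pi i\theta}\sigma_v(x))|.$$
In this case, for $x\neq0$, the function $\theta\mapsto\log|x|_\omega-\log|x|_v$ is a translate of $\log|2\cos\pi\theta|$. It therefore has mean zero and $L^2$ norm $O(1)$. We ignore the finitely many sites at which $|x-y|_\omega=0$ for some $x\ne y$ in $X$.

A *quadruple* is $q=(a,a',b,b')\in X^4$ with $\{a,a'\}\cap\{b,b'\}=\emptyset$. It is *degenerate* if $a=a'$ or $b=b'$. Put
$$P_1=(a-b)(a'-b'),\qquad P_2=(a-b')(a'-b),\qquad P_3=(a-a')(b-b'),$$
so that $P_1-P_2=P_3$. Define
$$\rho(q)=P_2/P_1,\qquad \ell(q)=(\log|\rho(q)|_v)_{v\in S}.$$
Let $P_i^\omega$ be the product of the values of $|\cdot|_\omega$ on the two factors of $P_i$.

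For $U\subset X$ write $f=1_U$. Let $\chi_1,\chi_2,\chi_3$ be the indicators of the events
$$f(a)=f(b)\ne f(a')=f(b'),\quad f(a)=f(b')\ne f(a')=f(b),\quad f(a)=f(a')\ne f(b)=f(b'),$$
respectively. Then
$$\chi_1-\chi_2=(f(a)-f(a'))(f(b)-f(b')),\qquad \chi_3-\chi_2=(f(a)-f(b))(f(a')-f(b')).\tag{2}$$
For degenerate $q$ we have $\chi_1=\chi_2=0$ and $\rho=1$.

**Lemma 6.** At each site there are a cyclic order on $X$ and weights $m_\omega(U)\ge0$, supported on arcs $U$ with $|U|\le N$, such that every nondegenerate $q$ satisfies
$$m_{i,\omega}(q):=\sum_U m_\omega(U)\chi_i(U,q)=\log\frac{\max_jP_j^\omega}{P_i^\omega}\qquad(i=1,2,3).\tag{3}$$
The weights are integrable in $\omega$.

*Proof.* We first put weights on the intervals $U$ of a linear order, with $2\le|U|<|X|$, so that
$$\sum_{U\ni x,y}m_\omega(U)=\log\frac{\operatorname{diam}_\omega X}{|x-y|_\omega}\qquad(x\ne y).\tag{4}$$

For finite $v$, let $m_\omega(U)$ be the length of the set of $t\in\mathbb R$ for which $U$ is a class of the equivalence relation $|x-y|_v\le e^t$. Then (4) is immediate. These classes are nested or disjoint, so they are intervals in some linear order.

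For infinite $v$, identify $X$ with its real image under $x\mapsto2\,\mathrm{Re}(e^{\pi i\theta}\sigma_v(x))$, with extreme points $x_-<x_+$. Let $m_\omega(U)$ be the mass of $\{s<t:X\cap(s,t)=U\}$ under the Liouville measure $ds\,dt/(t-s)^2$. For $x<y$, the left side of (4) is the mass of
$$\{s<x,\ y<t<x_+\}\cup\{x_-<s<x,\ t>x_+\}.$$
This equals $\log\frac{x_+-x}{y-x}+\log\frac{x_+-x_-}{x_+-x}$, proving (4). Integrability follows from (4).

By (2) and (4), $m_{i,\omega}+\log P_i^\omega$ does not depend on $i$. One of the three pairings of four ordered points is interlaced, and no interval separates its two pairs. So $\min_i m_{i,\omega}=0$, which gives (3).

Finally, close the order into a cycle and move the weight of each $U$ with $|U|>N$ to its complement. This changes no $\chi_i$. ∎

Put $m_v(U)=\int_0^1m_{(v,\theta)}(U)\,d\theta$ and $m(U)=\sum_vd_vm_v(U)$. Define $m_{i,v}(q)$ and $m_i(q)$ from these weights as in (3). Write $|E|$ for the Lebesgue measure of $E\subset[0,1)$.

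**Lemma 7.** Every quadruple satisfies $m_{1,v}-m_{2,v}=\ell_v$. For nondegenerate $q$ the following also hold.

(a) $m_1(q)=m_2(q)=m_3(q)$. Their common value $h(q)$ satisfies $h(q)\gg1$ and $\|\ell(q)\|\le2h(q)$.

(b) For every $v$ and measurable $E\subset[0,1)$,
$$\int_E(m_{1,\omega}+m_{2,\omega})\,d\theta\le|E|\,|\ell_v|+O\big(1_{v\mid\infty}|E|^{1/2}\big).$$
In particular, $\min(m_{1,v},m_{2,v})\ll1_{v\mid\infty}$.

(c) If $v\mid\infty$ and $|E|\le1/2$, then
$$-\log|1-\rho|_v\le2\int_{[0,1)\setminus E}m_{3,\omega}\,d\theta+O(1).$$

*Proof.* The mean of $\log P_i^\omega$ over $\theta$ is $\log|P_i|_v$. With (1) and (3), this gives the first assertion, the equalities in (a), and $\|\ell\|\le2h$. At an infinite site the largest $P_i^\omega$ is the sum of the other two. Hence $\sum_im_{i,\omega}\ge\log4$ there, and $3h\ge\log4$.

Put $\lambda_i=\log(\max_j|P_j|_v/|P_i|_v)$, so that $\lambda_1-\lambda_2=\ell_v$. For finite $v$ we have $m_{i,\omega}=\lambda_i$ and $\min(\lambda_1,\lambda_2)=0$. For infinite $v$, the difference $m_{i,\omega}-\lambda_i$ has $L^2$ norm $O(1)$ in $\theta$, and $\min(\lambda_1,\lambda_2)\le\log2$. Cauchy–Schwarz now gives (b), whose last assertion is the case $E=[0,1)$. It also gives (c), since $-\log|1-\rho|_v=\log|P_1/P_3|_v\le\lambda_3$. ∎

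## 3. Proof of Theorem 3

By decreasing $c$, we may assume that $r$ exceeds any given absolute constant. Suppose that for every $a\in A$ the numbers $w(b)(a-b)$ meet at most
$$D=N/(49r^{360})$$
cosets. In particular $N\ge r^{360}$. We derive a contradiction.

Write $b\sim_ab'$ if $w(b)(a-b)$ and $w(b')(a-b')$ lie in the same coset. Call $q=(a,a',b,b')\in A^2\times B^2$ *linked* if $b\sim_ab'$ and $b\sim_{a'}b'$. For linked $q$ the factors $w$ cancel, and $\rho(q)\in\Gamma$. We shall use only two facts:

* each relation $\sim_a$ has at most $D$ classes;
* the cross-ratios of linked quadruples generate a group of rank at most $r$.

Let $X=A\cup B$. Take the $\mathbb Q$-algebra generated by $X$ and the inverses of its nonzero differences, and reduce modulo a maximal ideal. By the Nullstellensatz the quotient is a number field. The reduction is injective on $X$, and both facts persist when we carry over the relations $\sim_a$.

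We may therefore use Section 2. The vectors $\ell(q)$, for linked $q$, span a subspace $V\subset\mathbb R^S$ of dimension at most $r$. Fix an Auerbach basis $(e_i)$ of $V$: the vectors $e_i$ and their coordinate functionals $e_i^*$ all have norm $1$. Every finite-dimensional normed space has such a basis.

Set
$$\eta_1=r^{-2},\qquad\eta_2=\eta_1^{10},\qquad\delta_j=\eta_j^4.$$
For $U\subset X$ put
$$\alpha=|U\cap A|/N,\qquad\beta=|U\cap B|/N,\qquad s=\alpha+\beta.$$
Sums below run over sets $U$, and $m$ means $m(U)$. All sets of positive weight have $s\le1$. We measure errors against
$$\Phi=\sum_{s>\delta_2}m\,s^2.$$

Two points, possibly equal, are *$\delta$-close* at a site if they lie in a common arc with at most $\delta N$ points. For $\delta\in\{\delta_1,\delta_2\}$, each point is $\delta$-close to at most $2\delta N$ points.

In Steps 1 and 2, $(\eta,\delta)$ is either $(\eta_1,\delta_1)$ or $(\eta_2,\delta_2)$.

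### Step 1. Small sets are negligible

**Lemma 8.** There is a bipartite graph $G\subset A\times B$ with all degrees at least $(1-\eta)N$ and the following property. If $q$ is linked and nondegenerate, and $\{a,a'\}\times\{b,b'\}\subset G$, then
$$\sum_{s\le\delta}m\,(\chi_1+\chi_2)\ll\eta\,h(q).$$

*Proof.* Put $\tau_v=1_{v\mid\infty}+\sum_i|(e_i)_v|$. Then $\sum_vd_v\tau_v\le r+1$, and $|u_v|\le\tau_v\|u\|$ for all $u\in V$.

Let $\gamma(a,b)$ be the integral of $\tau_v$ over the sites where $a,b$ are $\delta$-close. Each row sum and column sum of $\gamma$ is at most $2\delta N(r+1)\le\eta^3N$. So $G=\{(a,b):\gamma(a,b)\le\eta^2\}$ has the required degrees.

Given $q$, let $E_v$ be the set of $\theta$ for which one of its four edges is $\delta$-close at $(v,\theta)$. Then $\sum_vd_v\tau_v|E_v|\le4\eta^2$. Only these sites contribute to the sum in the lemma. By Lemma 7(b) and Cauchy–Schwarz, that sum is at most
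$$\sum_vd_v|E_v||\ell_v|+O\Big(\sum_{v\mid\infty}d_v|E_v|^{1/2}\Big)\le4\eta^2\|\ell(q)\|+O(\eta).$$
Now apply Lemma 7(a). ∎

### Step 2. A variance inequality

Fix any function $\xi:A\to\{\pm1\}$, and choose a random quadruple as follows.

1. Choose $(a,b)$ uniformly from $G$.
2. Choose $b'$ uniformly from $\mathcal L=\{y\in B:(a,y)\in G,\ y\sim_ab\}$.
3. Let $a'$ be a conditionally independent copy of $a$, given $(b,b',\xi(a))$.

Given $(a,\mathcal L)$, the points $b,b'$ are independent and uniform on $\mathcal L$. The triples $(a,b,b')$ and $(a',b,b')$ have the same law. Thus $q$ is linked, and each of its four edges is uniform on $G$.

We first bound the probability of degeneracy. Put $R=\sqrt{N/D}=7r^{180}$. There are at most $ND$ pairs $(a,\mathcal L)$, so
$$\Pr(|\mathcal L|<R)\le NDR/|G|\le2/R.$$
Also $\Pr(b=b',|\mathcal L|\ge R)\le1/R$. A triple $(a,b,b')$ with $|\mathcal L|\ge R$ has probability at most $1/(R|G|)$. Summing over the at most $2N^2$ values of $(b,b',\xi(a))$ gives
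$$\Pr(a=a',|\mathcal L|\ge R)\le2N^2/(R|G|)\le4/R.$$
Therefore
$$\Pr(q\text{ is degenerate})\le7/R=\eta_2\delta_2^2.\tag{5}$$

For a set $U$ with indicator $f$, define
$$p_i=\mathbb E\chi_i,\qquad\varphi=\mathbb E[f(a)\mid b,b',\xi(a)],\qquad\psi=|U\cap\mathcal L|/|\mathcal L|,$$
$$\Delta=\mathbb E(\varphi-\alpha)^2+\mathbb E(\psi-\beta)^2+(\alpha-\beta)^2.$$
The degree bounds give
$$\mathbb E\varphi=(1+O(\eta))\alpha,\qquad\mathbb E\psi=(1+O(\eta))\beta,\qquad\mathbb Ef(a)f(b)\le\frac{\alpha\beta}{1-\eta}.$$
It follows that $p_1,p_2\le s^2$. By (2),
$$p_3-p_2=\mathbb E\varphi^2+\mathbb E\psi^2-2\mathbb Ef(a)f(b)\ge\Delta-O(\eta s^2).\tag{6}$$

We also claim that
$$p_3\gg s^2\qquad\text{if }0<s\le\delta.\tag{7}$$
If $\alpha>2\beta$, this follows from (6), since $\Delta\ge s^2/9$. Otherwise put $t=\mathbb E[f(b)f(b')(1-\varphi)]$. Then
$$t=\mathbb E[(1-f(a))\psi^2]\ge\big(\mathbb Ef(b)-\mathbb Ef(a)f(b)\big)^2\ge\beta^2/4,$$
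and $\mathbb Ef(b)f(b')\le t+2\alpha\beta\le17t$. By Cauchy–Schwarz,
$$p_3\ge\mathbb E[f(b)f(b')(1-\varphi)^2]\ge t/17\gg s^2.$$

**Lemma 9.** For either choice of $(\eta,\delta)$ and every $\xi$,
$$\sum_{s\le\delta}m\,(p_1+p_2)+\sum_{\delta_2<s\le\delta}m\,s^2+\sum_{s>\delta}m\,\Delta\ \ll\ \eta\Phi.$$

*Proof.* Let $\bar h$ and $p_3'$ be the expectations of $h(q)$ and $\chi_3$, with both replaced by $0$ on degenerate quadruples. By Lemma 7(a),
$$\bar h=\sum m\,p_2=\sum m\,p_3'.$$
Lemma 8 gives $\sum_{s\le\delta}m(p_1+p_2)\ll\eta\bar h$, while $\sum_{s>\delta}mp_2\le\Phi$. So $\bar h\le2\Phi$, which bounds the first sum in the lemma. Next,
$$\sum_{s\le\delta}m\,p_3'+\sum_{s>\delta}m\,(p_3'-p_2)=\sum_{s\le\delta}m\,p_2\ll\eta\Phi.$$
For $s>\delta_2$, (5) gives $p_3'\ge p_3-\eta s^2$. Discard the nonnegative terms with $s\le\delta_2$ on the left, and apply (7) and (6). ∎

### Step 3. The second use of low rank

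Call $U$ *big* if $s>\delta_1$. Lemma 9 with $\eta=\eta_1$ gives
$$\sum_{\delta_2<s\le\delta_1}m\,s^2\ll\eta_1\Phi.\tag{8}$$

From now on $G$, $p_i$ and $\Delta$ refer to $\eta=\eta_2$. We have $\sum_{\rm big}m\le\eta_1^{-8}\Phi$. Lemma 9 and Cauchy–Schwarz therefore give, for every $\xi$,
$$\sum_{\rm big}m\,(\sqrt\Delta+\eta_2)\ll\eta_1\Phi.\tag{9}$$

Define $k:A\times B\to\mathbb R^S$ by
$$k(a,b)_v=\sum_{\rm big}m_v(U)\,(f(a)-\alpha)(f(b)-\beta).$$
Write $\operatorname{av}$ for uniform averages over $A$ or $B$.

**Lemma 10.** $\operatorname{av}_{a,b}\|k(a,b)\|\ll\Phi/r$.

*Proof.* We first approximate $k$ by a function with values in $V$. Take $\xi\equiv1$. Put $g(a,b)=\mathbb E[\ell(q)\mid a,b]\in V$ on $G$, and $g=0$ off $G$. Recall that
$$\ell_v(q)=\sum_Um_v(U)(\chi_1-\chi_2).$$
The sets that are not big contribute a vector of mean norm at most $\sum_{s\le\delta_1}m(p_1+p_2)$. This is $O(\eta_1\Phi)$ by Lemma 9, (8) and $p_1,p_2\le s^2$.

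For a big set, (2) gives
$$\mathbb E[\chi_1-\chi_2\mid a,b]=\mathbb E[(f(a)-\varphi)(f(b)-f(b'))\mid a,b].$$
This differs from $(f(a)-\alpha)(f(b)-\beta)$ by at most $\mathbb E[|\varphi-\alpha|\mid a,b]+|\psi-\beta|$, which has mean at most $2\sqrt\Delta$. The pairs outside $G$ have density at most $\eta_2$, and $\|k\|\le\sum_{\rm big}m$ everywhere. So by (9),
$$\operatorname{av}_{a,b}\|g-k\|\ll\eta_1\Phi.\tag{10}$$

Now let $\xi$ be arbitrary, and use the random quadruple built from it. Since $\mathbb E[\xi(a)(f(a)-\alpha)]=\mathbb E[\xi(a)(\varphi-\alpha)]$, we have
$$|\operatorname{av}_a\xi(a)(f(a)-\alpha)|\le\sqrt\Delta+O(\eta_2).$$
By (9),
$$\|\operatorname{av}_a\xi(a)k(a,b)\|\ll\eta_1\Phi\qquad\text{for all }b\text{ and all }\xi.\tag{11}$$

Fix $b$, and let $\xi_i(a)\in\{\pm1\}$ be the sign of $e_i^*(g(a,b))$. Then
$$\operatorname{av}_a\|g\|\le\sum_i\operatorname{av}_a|e_i^*(g)|\le\sum_i\|\operatorname{av}_a\xi_i(a)g(a,b)\|\ll r\big(\eta_1\Phi+\operatorname{av}_a\|g-k\|\big),$$
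by (11). Average over $b$, and use (10) and $r\eta_1=1/r$. ∎

### Step 4. Bounding $\Phi$

Let $q$ now be uniform on $A^2\times B^2$. A superscript "big" restricts the defining sums to big sets. By (2), the vector $\ell^{\rm big}=(m_{1,v}^{\rm big}-m_{2,v}^{\rm big})_v$ equals
$$k(a,b)-k(a,b')-k(a',b)+k(a',b').$$
Hence
$$\mathbb E\|\ell^{\rm big}\|\ll\Phi/r.\tag{12}$$

By Lemma 7(b),
$$m_{1,v}^{\rm big}+m_{2,v}^{\rm big}\le|\ell_v^{\rm big}|+O(1_{v\mid\infty}).$$
This is trivially true for degenerate $q$ as well. Since $\mathbb E(\chi_1+\chi_2)=4\alpha(1-\alpha)\beta(1-\beta)$, we obtain
$$\sum_{\rm big}m\,\alpha(1-\alpha)\beta(1-\beta)\ll\Phi/r+1.$$

For $s\le1$ we have $s^2\ll\alpha(1-\alpha)\beta(1-\beta)+(\alpha-\beta)^2$. Indeed, if $|\alpha-\beta|\le s/2$, then $s/4\le\alpha,\beta\le3/4$. Lemma 9 bounds $\sum_{\rm big}m(\alpha-\beta)^2$ by $O(\eta_2\Phi)$. Together with (8), this gives $\Phi\ll\Phi/r+1$. As $r$ is large,
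$$\Phi\ll1.\tag{13}$$

### Step 5. An impossible configuration

Choose an infinite place $v$ with probability $d_v$. Choose $a_1,a_2,a_3\in A$ and $b_1,b_2,b_3\in B$ independently and uniformly. Consider the nine quadruples $(a_i,a_{i'},b_j,b_{j'})$ with $i<i'$ and $j<j'$.

Let $E$ be the set of $\theta$ for which some two of the six points are $\delta_1$-close at $(v,\theta)$. Then $\mathbb E|E|\le30\delta_1$. For each of the nine quadruples, (12) and (13) give $\mathbb E|\ell_v^{\rm big}|\ll1/r$. Also $\mathbb E\,m_{3,v}^{\rm big}\le\Phi\ll1$, because $\mathbb E\chi_3\le\alpha^2+\beta^2$.

By Markov's inequality we can fix $v$ and the six points so that
$$|E|\ll\delta_1,\qquad|\ell_v^{\rm big}|\ll1/r,\qquad m_{3,v}^{\rm big}\ll1$$
for all nine quadruples. The six points are distinct, since $|E|<1$.

For $\theta\notin E$, only big sets contribute to $m_{i,\omega}$. So Lemma 7(b) gives
$$|\ell_v|\le|\ell_v^{\rm big}|+|E||\ell_v|+O(|E|^{1/2}),$$
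and Lemma 7(c) gives $-\log|1-\rho|_v\le O(1)$. Identify the points with their images under $\sigma_v$. All nine cross-ratios then satisfy
$$|\rho|=1+O(1/r),\qquad|1-\rho|\gg1.\tag{14}$$

For $i,j\in\{2,3\}$ put $z_{ij}=1/\rho(a_1,a_i,b_1,b_j)$. These numbers also satisfy (14). Moreover
$$z_{ij}-1=\frac{a_1-a_i}{a_i-b_1}\cdot\frac{b_1-b_j}{a_1-b_j},$$
so
$$(z_{22}-1)(z_{33}-1)=(z_{23}-1)(z_{32}-1).\tag{15}$$
Any $z$ satisfying (14) has
$$\frac{z-1}{\bar z-1}=-z+\frac{|z|^2-1}{\bar z-1}=-z+O(1/r).$$
Dividing (15) by its complex conjugate gives $z_{22}z_{33}=z_{23}z_{32}+O(1/r)$. Hence
$$\rho(a_2,a_3,b_2,b_3)=\frac{z_{23}z_{32}}{z_{22}z_{33}}=1+O(1/r).$$
For large $r$ this contradicts (14). Theorem 3 is proved. ∎

## 4. From small product sets to few cosets

The point of the next result is that the number of cosets is linear in $D$, while the rank bound does not depend on $D$.

**Proposition 11.** Let $M\ge3$ and $L=\log M$. Let $Z,U_1,\dots,U_n\subset\mathbb C^*$ be nonempty sets of size at most $M$, where $n\le M$. Suppose $|ZU_i|\le D|Z|$ for every $i$. Then there is a group $\Gamma\le\mathbb C^*$ of rank at most $\exp(O(L^{2/3}))$ such that each $U_i$ meets at most $D\exp(O(L^{2/3}))$ cosets of $\Gamma$.

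Write $\mathbf H$ for entropy and $\mathbf I$ for mutual information. All random variables are finitely supported.

**Lemma 12.** Let $L\ge1$. Let $X,Z$ be random variables in a $\mathbb Q$-vector space, and let $\iota$ be a random index, with $Z$ independent of $(\iota,X)$. Suppose that $Z$ takes at most $e^L$ values, and so does $X$ given any value of $\iota$. Then there is a subspace $V$ of dimension at most $\exp(O(L^{2/3}))$ with
$$\mathbf H(X\bmod V\mid\iota)\le\mathbf I(X;X+Z\mid\iota)+O(L^{2/3}).$$

*Proof.* Put $J=\lceil L^{2/3}\rceil$ and $W=(\iota,X+Z)$.

*First we find a variable $Y$, independent of $(\iota,X,Z)$, with*
$$\mathbf H(Y)\le2^JL,\qquad\mathbf I(X;X+Y\mid W)\le2L/J.\tag{16}$$

Take independent copies $(\iota_j,X_j,Z_j)$, $1\le j\le2^J$, and put $R_m=\sum_{j\le m}(X_j+Z_j)$. For the moment, all entropies are conditional on $\iota$ and all the $\iota_j$. Put
$$u_m=\mathbf H(X+R_m)-\mathbf H(R_m),\qquad w_m=\mathbf H(Z+R_m)-\mathbf H(R_m).$$
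These equal $\mathbf I(X;X+R_m)$ and $\mathbf I(Z;Z+R_m)$. They lie in $[0,L]$ and are nonincreasing by data processing. So some $m=2^j-1$ with $0\le j<J$ satisfies
$$u_m+w_m-u_{2m+1}-w_{2m+1}\le2L/J.$$

Put $Y=R_m$, $T=R_{2m}-R_m$ and $\Sigma=X+Z+Y+T$. Submodularity and independence give
$$
\begin{aligned}
\mathbf H(X+Z,X+Y)+\mathbf H(T)+\mathbf H(\Sigma)
&\le\mathbf H(X+Z,X+Y,\Sigma)+\mathbf H(\Sigma)\\
&\le\mathbf H(X+Z,\Sigma)+\mathbf H(X+Y,\Sigma)\\
&=\mathbf H(X+Z)+\mathbf H(Y+T)+\mathbf H(X+Y)+\mathbf H(Z+T).
\end{aligned}
$$
Rearranging,
$$\mathbf H(X+Y\mid X+Z)-\mathbf H(Y)\le u_m+w_m-\big(\mathbf H(\Sigma)-\mathbf H(Y+T)\big).$$
The last bracket equals $\mathbf I(X;X+Z+R_{2m})+w_{2m}$. By data processing it is at least $u_{2m+1}+w_{2m+1}$. So the left side is at most $2L/J$.

Fix values of $\iota_1,\dots,\iota_m$ for which this bound still holds, leaving $\iota$ random. The resulting $Y$ has $\mathbf H(Y)\le2mL$ and satisfies (16).

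*Next we define $V$.* Let $p$ be the law of $Y$, put $K=e^{2J+2}$, and set
$$\operatorname{ov}(d)=\sum_y\min(p(y),p(y+d)),\qquad V=\operatorname{span}\{d:\operatorname{ov}(d)\ge1/(10K)\}.$$
For a probability distribution $p'$ on a line parallel to $d\neq0$,
$$\sum_y\min(p'(y),p'(y+d))\le1-\max p'\le\mathbf H(p').$$
For the first inequality, fix a mode of $p'$. Charge the pair $\{y,y+d\}$ to $y$ if $y$ precedes the mode in direction $d$, and to $y+d$ otherwise. No point is charged twice, and the mode is never charged.

Choose a basis $d_1,\dots,d_e$ of $V$ from its defining set and extend it to a basis of the ambient space. Let $Y_i$ be the coordinates of $Y$. The chain rule and the last inequality give
$$\mathbf H(Y)\ge\sum_{i\le e}\mathbf H\big(Y_i\mid(Y_j)_{j\ne i}\big)\ge\sum_{i\le e}\operatorname{ov}(d_i)\ge\frac e{10K}.$$
Hence $\dim V\le10K2^JL=\exp(O(L^{2/3}))$.

*Finally we show that $W$ nearly determines $X\bmod V$.* Let $p_x$ be the law of $x+Y$, and $q_w$ the law of $X+Y$ given $W=w$. Call $(w,x)$ *good* if the relative entropy $\mathrm{KL}(p_x\|q_w)$ is at most $J$. Its mean is $\mathbf I(X;X+Y\mid W)$, so $(W,X)$ fails to be good with probability at most $2L/J^2$.

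For good $(w,x)$,
$$\sum_yp_x(y)\log^+\frac{p_x(y)}{q_w(y)}\le J+1,$$
because the negative part of the sum defining relative entropy is at most $1$ in absolute value. By Markov's inequality, the restriction $p_x^*$ of $p_x$ to $\{p_x\le Kq_w\}$ has mass at least $1/2$.

Fix $w$, and suppose that $t=\lceil4K\rceil$ good values $x_1,\dots,x_t$ lie in distinct cosets of $V$. Then $\operatorname{ov}(x_i-x_j)<1/(10K)\le1/(2t)$ for $i\ne j$. Therefore
$$K\ge\sum_y\max_ip_{x_i}^*(y)\ge\frac t2-\sum_{i<j}\operatorname{ov}(x_i-x_j)>\frac t4\ge K,$$
a contradiction. So for each $w$ the good values lie in at most $5K$ cosets. It follows that
$$\mathbf H(X\bmod V\mid W)\le\log2+\log(5K)+\frac{2L}{J^2}\,L=O(L^{2/3}).$$
Since $\mathbf H(X\bmod V\mid\iota)\le\mathbf I(X;X+Z\mid\iota)+\mathbf H(X\bmod V\mid W)$, the lemma follows. ∎

*Proof of Proposition 11.* We may assume $1\le D\le M$. Let $\mathcal R$ be any nonempty set of pairs $(i,u)$ with $u\in U_i$. Take $(\iota,X)$ uniform on $\mathcal R$, and independently take $\zeta$ uniform on $Z$. Then
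$$\mathbf I(X;X\zeta\mid\iota)=\mathbf H(X\zeta\mid\iota)-\log|Z|\le\log D.$$

The quotient of $\mathbb C^*$ by its torsion subgroup is a $\mathbb Q$-vector space. Passing to it cannot increase this mutual information. Lemma 12 gives a subspace $V$ with
$$\mathbf H(X\bmod V\mid\iota)\le H:=\log D+O(L^{2/3}).$$

By Markov's inequality, with probability at least $1/(H+1)$ the coset of $X$ has conditional probability at least $e^{-H-1}$ given $\iota$. For each index there are at most $e^{H+1}$ such cosets. Remove from $\mathcal R$ the pairs they cover, which form a proportion $\gg1/L$.

Start with all pairs, of which there are at most $M^2$, and repeat. After $O(L^2)$ rounds none remains. Take $\Gamma$ to be the preimage in $\mathbb C^*$ of the sum of the subspaces used. ∎

## 5. Proofs of the remaining results

**Theorem 1.** We may assume $Z\ne\emptyset$. Choose disjoint sets $A'\subset A$ and $B'\subset-B$ of size $\lfloor N/2\rfloor$. Put
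$$D=\max_{a\in A'}|Z(a-B')|/|Z|,\qquad L=\log M.$$
Apply Proposition 11 to the sets $a-B'$, $a\in A'$. Each meets at most $D\exp(O(L^{2/3}))$ cosets of a single group of rank at most $\exp(O(L^{2/3}))$. Theorem 3 with $w\equiv1$ gives $D\ge N\exp(-O(L^{2/3}))$. ∎

**Corollary 2.** For part 1, take $B=\pm A$ and $Z=A\setminus\{0\}$, and note that $A(A\pm A)\subset AA\pm AA$. Part 2 follows by induction on $n$, taking $Z=(A\pm A)^{(n-1)}\setminus\{0\}$ and $M=|A|^{2n}$.

For part 3, let $Q_j=a_0+\{0,a_1\}+\dots+\{0,a_j\}$, so that $|Q_j|\le2|Q_{j-1}|$. Take the least $j$ with $|Q_j|\ge\sqrt{|Q|/2}$. Then $|Q_j|\le\sqrt{2|Q|}$. Write $Q=Q_j+Q'$, where $Q'$ is the sum of the remaining summands. Then $|Q'|\ge|Q|/|Q_j|\ge\sqrt{|Q|/2}$.

Thus $Q\supset A+B$ with $|A|=|B|\ge\sqrt{|Q|/2}$. Apply Theorem 1 inductively with $Z=Q^{(n-1)}\setminus\{0\}$ and $M=|Q|^n$. ∎

The same proof applies to the cubes with any fixed finite digit set considered in [19].

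**Corollary 4.** For the first assertion, apply Theorem 3 to $A$ and $-B$, with $\Gamma$ generated by the primes dividing the product. For the second, take two disjoint halves of the set and let $\Gamma$ be the unit group, whose rank is less than $d$. In both cases only one coset occurs. ∎

**Theorem 5.** Let $\Lambda$ be the set of dot products and $t=|\Lambda|$. After keeping a positive proportion of $P$ and rotating, we may assume that all points have positive coordinates. By dyadic pigeonholing there are a set $A$ of $N$ positive slopes and sets $Z_a\subset\mathbb R_{>0}$ of a common size $T$ such that
$$\{z(1,a):a\in A,\ z\in Z_a\}\subset P,\qquad NT\gg n/\log n.$$
For all $a,b\in A$,
$$(1+ab)Z_aZ_b\subset\Lambda.\tag{17}$$
In particular $t\ge T$, so we may assume that $N$ is large.

We first recall a standard estimate (see [8, 13]). The Szemerédi–Trotter theorem [20] bounds the incidences between $x$ points and $y$ lines by $O((xy)^{2/3}+x+y)$. For each $a\in A$, our $NT$ points lie on at most $t$ lines perpendicular to $(1,a)$. Hence $N^2T\ll(N^2Tt)^{2/3}+NT+Nt$, and so
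$$t\gg NT^{1/2}.\tag{18}$$

Now put $D=t/T$ and fix $a_0\in A$. By (17), $|Z_{a_0}Z_b|\le D|Z_{a_0}|$ for every $b\in A$. Proposition 11 gives a group $\Gamma$ of rank at most $n^{o(1)}$ such that each $Z_b$ meets at most $Dn^{o(1)}$ cosets. Choose $z_b\in Z_b$ with
$$|Z_b\cap z_b\Gamma|\ge TD^{-1}n^{-o(1)}.$$

By (17), each coset $z_az_b(1+ab)\Gamma$ contains at least this many elements of $\Lambda$. So for each $a$, the numbers
$$z_b(1+ab)=bz_b\,\big(a-(-1/b)\big),\qquad b\in A,$$
meet at most $D^2n^{o(1)}$ cosets. Apply Theorem 3 with $B=\{-1/b:b\in A\}$ and $w(-1/b)=bz_b$. It gives $D^2\ge Nn^{-o(1)}$, that is,
$$t\ge TN^{1/2}n^{-o(1)}.$$
Multiplying by (18) yields $t^2\ge(NT)^{3/2}n^{-o(1)}=n^{3/2-o(1)}$. ∎
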